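\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{theointro}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\N{\mathbb{N}}
\def\h{\hbar}\def\a{\alpha}\def\b{\beta}\def\e{\varepsilon}\def\d{\delta}\def\l{\lambda}
\def\X{\widetilde{X}}\def\K{\mathcal{K}}\def\U{\mathcal{U}}\def\Co{\mathcal{C}}\def\D{\mathcal{D}}
\def\w{\mathbf{c}}
\newcommand{\stars}{\begin{center}$\ast\ast\ast$\end{center}}
\newcommand{\step}[1]{\begin{center}\textbf{#1}\end{center}}

\begin{document}
\title{Resurgence of WKB solutions of linear $q$-difference equations}
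\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the formal WKB solutions, as $q$ goes to $1$, of a linear $q$-difference system of arbitrary rank. We assume that the eigenvalues of the limit matrix are distinct and do not merge at $0$ or $\infty$. We prove that these series are resurgent: their Borel transforms have an endless analytic continuation, with singularities among the periods of the spectral curve. It follows that the quantum periods are resurgent. The proof also covers finite difference systems, and singularly perturbed differential systems of arbitrary rank.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Let $\h$ be a small parameter and put $z=e^{x}$, $q=e^{\h}$. A linear $q$-difference system then reads
$$Y(x+\h)=A(x,\h)Y(x).$$
If the eigenvalues of $A(x,0)$ are distinct, each of them, say $\l$, gives a formal solution
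$$Y=\exp\Big(\frac1\h\int^{x}\log\l\,dx\Big)\sum_{k\geq0}y_{k}(x)\h^{k},$$
called a WKB solution. The series diverges in general. The exact WKB method rests on the conjecture that it is resurgent\footnote{In this paper, ``resurgent'' means that the Borel transform is endlessly continuable. See Definition~\ref{defres}.}, and that the singularities of its Borel transform lie at periods of the form $\log\l\,dx$. We prove this for systems of any rank, under a generic condition at $z=0$ and $z=\infty$.
\stars
For the Schr\"odinger equation, the question goes back to Voros \cite{Vo} and \'Ecalle \cite{Ec}; see also \cite{DDP}. The analytic continuation of the Borel transform was studied by Getmanenko and Tamarkin \cite{GT}, and resurgence was established for a general class of second order equations by Nikolaev \cite{Ni}. From order three on, several characteristic directions interact and new Stokes lines appear \cite{BNR,HKT}. Nemes \cite{Ne} proved Borel summability for certain higher order equations on suitable domains. General resurgence conjectures are formulated by Kontsevich and Soibelman in \cite{KoS}.

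A difference equation behaves like a differential equation of infinite order, since $\log\l$ has infinitely many branches. Asymptotic solutions are constructed in \cite{FK}, for instance. Resurgence is known for equations of order one, where it reduces to the Euler--Maclaurin formula \cite{CG,GK}. Grassi, Hao and Neitzke \cite{GHN} conjectured that, for quantum mirror curves, the Borel singularities are central charges, that is, relative periods of the spectral curve. They verified this for $\C^{3}$ and the resolved conifold; see also \cite{AHT}. The monodromy of second order equations is studied by exact WKB methods in \cite{DL}. We know of no earlier proof of resurgence for general difference systems of rank at least two, or for general differential systems of rank at least three.
\stars
We start from the method used by Dreyfus \cite{Dr} for the confluence of meromorphic solutions. He divides by the solutions of the diagonal part, writes the remaining entries as iterated Jackson integrals, and compares these with ordinary iterated integrals. In his setting the matrix tends to the identity and the comparison yields the limit at $q=1$. Here the limit matrix is not the identity and we need all orders in $\h$. So we make the comparison exact, by writing the Jackson integral as a superposition of ordinary integrals. Each term of the expansion becomes an integral over paths whose pieces are coloured by branches of $\log\l$.

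To continue the Borel transform, we must deform these cycles of integration, with estimates that are uniform in their dimension. Sauzin \cite{Sa} and Kamimoto--Sauzin \cite{KS} did this for iterated convolutions, by means of an explicit vector field. The idea of applying Picard--Lefschetz theory to spaces of paths is found in \cite{KoS}. Our new step is to deform all the cycles at once, over a compact space of Young measures which contains every colouring. Compactness gives uniform Lipschitz bounds. Hadamard's inequality then gives convergence, as in Fredholm theory.

In \S\ref{sec1} we state the assumptions and recall the formal theory. In \S\ref{sec2} we give the integral representation. In \S\ref{sec3} we show that the action of a coloured path can be moved freely unless it is close to a period. In \S\ref{sec4} we prove the following result, whose precise form is Theorem~\ref{main} and Corollary~\ref{cor}.

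\begin{theointro}
Consider a linear $q$-difference, difference or differential system of arbitrary rank satisfying \textbf{(H1)} and \textbf{(H2)} below. Its normalized WKB solutions and its quantum periods are resurgent. For a suitable normalization and every $L>0$, the Borel transform continues along all paths of length at most $L$ that avoid a finite set of periods of the spectral curve.
\end{theointro}

We do not prove exponential bounds, hence we do not prove Borel summability. Nor do we decide which periods are actually singular. See Remark~\ref{limits}.

\section{Formal study of the systems}\label{sec1}

\subsection{Assumptions}
Let $A(x,\h)$ be an $r\times r$ matrix and $A_{0}(x):=A(x,0)$. We treat two cases together:
$$\begin{array}{lll}
(\Delta)&Y(x+\h)=A(x,\h)Y(x),&A_{0}\hbox{ rational in }e^{x}\hbox{, or rational in }x;\\[3pt]
(\partial)&\h Y'(x)=A(x,\h)Y(x),&A_{0}\hbox{ rational in }x\hbox{, and }r\geq2.
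\end{array}$$
We assume:
\begin{trivlist}
\item \textbf{(H1)} There is a set $\Sigma\subset\C$ with the following properties. It is finite or, if $A_{0}$ is rational in $e^{x}$, it is a finite union of classes modulo $2\pi i\Z$. With $X:=\C\setminus\Sigma$, the matrix $A$ is holomorphic near $X\times\{0\}$. On $X$, the eigenvalues $\l_{1},\dots,\l_{r}$ of $A_{0}$ are distinct, and they are non zero in case $(\Delta)$.
\item \textbf{(H2)} In case $(\Delta)$, no quotient $\l_{j}/\l_{k}$ with $j\neq k$ tends to $1$ as $e^{x}\to0$ or $e^{x}\to\infty$ (as $x\to\infty$, if $A_0$ is rational in $x$). In case $(\partial)$, at each point of $\Sigma\cup\{\infty\}$, the Puiseux orders of the forms $(\l_{j}-\l_{k})dx$, $j\neq k$, are either all $>-1$ or all $\leq-1$, and the second alternative holds at $\infty$.
\end{trivlist}
In case $(\partial)$, let $E$ be the set of points of $\Sigma$ where the second alternative holds. In case $(\Delta)$, let $E:=\varnothing$. Put $B:=\Sigma\setminus E$. Turning points may have any multiplicity.

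A \emph{momentum} is a branch of some $\log\l_{j}$ in case $(\Delta)$, and a branch of some $\l_{j}$ in case $(\partial)$. A \emph{gap} is a difference of two momenta. A gap that is not identically zero has no zero on $X$. Let $m(x)>0$ be the least modulus of a non zero gap at $x$, and let
$$\rho(x):=\min\big(1,\mathrm{dist}(x,\Sigma)\big).$$

\begin{lem}\label{gap}
\begin{enumerate}
\item There is $C_{1}$ such that $|\a'|\leq C_{1}|\a|/\rho$ on $X$ for every gap $\a$. The derivatives of the gaps are uniformly bounded on compact subsets of $X$.
\item Each $b\in B$ has a punctured neighbourhood on which, for every gap $\a$, the radial integral $\int_{b}^{x}\a\,dx$ is a primitive of $\a$, of modulus at most $C\rho(x)|\a(x)|$. The constant $C$ does not depend on $\a$.
\item The paths in $X$ with a given origin and with $\int m|dx|\leq L$ stay in a compact subset of $\C\setminus E$.
\end{enumerate}
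\end{lem}

\begin{proof}
In case $(\partial)$ there are finitely many gaps. They are convergent Puiseux series near each point of $\Sigma\cup\{\infty\}$, and the assertions follow from \textbf{(H2)}.

In case $(\Delta)$, a gap is a constant in $2\pi i\Z$ or a branch of $\log(\l_{j}/\l_{k})$. Hence $\a'=O(1/\rho)$ uniformly. Let $b\in B$. If $\l_{j}/\l_{k}$ tends to $1$ at $b$, one branch of its logarithm is a Puiseux series of positive order, for which (1) and (2) are clear near $b$. All the other non zero gaps are uniformly bounded below near $b$. For them (1) follows, and the bound in (2) follows from
$$|\a(b+t(x-b))|\leq|\a(x)|+C|\log t|,\qquad 0<t\leq1.$$
The radial integral is a primitive because the integral of $\a$ over an arc of fixed angle centred at $b$ tends to $0$ with the radius. Finally, by \textbf{(H2)}, $m$ is bounded below outside small disjoint discs centred on $\Sigma$. This completes (1) and gives (3).
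\end{proof}

\begin{defi}
For $x_{-},x_{+}\in X$, the set of \emph{periods} $\Pi(x_{-},x_{+})$ consists of the finite sums $\sum_{e}\int_{\gamma_{e}}\a_{e}\,dx$ of the following kind. The $\gamma_{e}$ are consecutive paths leading from $x_{-}$ to $x_{+}$. They lie in $X$ except for the intermediate endpoints, which belong to $B$ and are approached radially. Each $\a_{e}$ is a gap, possibly zero, continued along $\gamma_{e}$.
\end{defi}

\subsection{Formal solutions}
Let $\X$ be the universal cover of $X$. We use the same letter for a point of $\X$ and for its projection. On $\X$, choose a momentum $p_{j}$ for each eigenvalue, and a primitive $S_{j}$ of $p_{j}$. Put $S:=\mathrm{Diag}(S_{j})$. Let $T$ be a holomorphic invertible matrix of eigenvectors of $A_{0}$. Define $M(x,\h)$, holomorphic near $\X\times\{0\}$, by
$$\begin{array}{ll}
(\Delta)&\mathrm{Id}+\h M=e^{-(S(x+\h)-S(x))/\h}\,T(x+\h)^{-1}A(x,\h)T(x),\\[3pt]
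(\partial)&\h M=T^{-1}(A-A_{0})T-\h T^{-1}T'.
\end{array}$$
Multiplying the $j$-th column of $T$ by $e^{t(x)}$ subtracts $t'$ from $M_{jj}(x,0)$. So we may assume $M_{jj}(x,0)=0$.

Since the numbering is arbitrary, we only consider the solutions $Y=e^{S_{1}/\h}y$, where $y=T\varphi$ is a power series in $\h$ with holomorphic coefficients. We call $y$ a \emph{WKB amplitude}. Put
$$\D_{j}:=\h\partial_{x}+p_{1}-p_{j}.$$
If $F$ is a power series that converges for $|t|<R$, then $F(\D_{j})$ is defined, coefficient by coefficient in $\h$, wherever $|p_{1}-p_{j}|<R$. The map $F\mapsto F(\D_{j})$ is a ring morphism, and $e^{\D_{j}}$ is the shift by $\h$ conjugated by $e^{(S_{1}-S_{j})/\h}$. The system becomes
\begin{equation}\label{sys}
(\Delta)\quad(e^{\D_{j}}-1)\varphi_{j}=\h(M\varphi)_{j},\qquad\qquad(\partial)\quad\D_{j}\varphi_{j}=\h(M\varphi)_{j}.
\end{equation}
The two lowest orders of (\ref{sys}) show that the first non zero coefficient of a solution is a constant multiple of the first basis vector $e_{1}$. Hence, once we have a solution $\varphi=e_{1}+O(\h)$, every other solution is its product by an element of $\C[[\h]]$.

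\subsection{Resurgent series}
The Borel transform of $\sum a_{k}\h^{k}$ is $\sum_{k\geq1}a_{k}\xi^{k-1}/(k-1)!$.

\begin{defi}[\cite{CNP,KS}]\label{defres}
A series is \emph{resurgent} if its Borel transform converges near $0$ and has the following property. For every $L>0$ there is a finite set $\Omega_{L}$ such that it continues analytically along every Lipschitz path $\gamma:[0,1]\to\C$ of length at most $L$ with $\gamma(0)=0$ and $\gamma(]0,1])\cap\Omega_{L}=\varnothing$.
\end{defi}

The next result is needed only for Corollary~\ref{cor}.

\begin{theo}[\cite{KS}]\label{ks}
Substituting finitely many resurgent series without constant term into a convergent power series gives a resurgent series.
\end{theo}

\section{Integral representation of the formal solutions}\label{sec2}

Fix a biholomorphism $\zeta$ from $\X$ onto a disc or the plane. Words such as ``segment'' and ``convex'' refer to this coordinate. Fix $x_{-}\in\X$ and a relatively compact convex open set $U\subset\X$ containing it. In case $(\Delta)$, fix $R_{0}\in\pi+2\pi\N$ with $|p_{1}-p_{j}|<R_{0}/2$ on $\overline U$ for all $j$.

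\subsection{From Jackson integrals to ordinary integrals}
In case $(\Delta)$, the vector $Z=e^{(S_{1}-S)/\h}\varphi$ satisfies
$$Z(x+\h)-Z(x)=\h\,e^{-S/\h}Me^{S/\h}Z(x).$$
Variation of constants, as in \cite[\S3]{Dr}, expands $Z$ into iterated sums $\h\sum_{k\geq1}f(x-k\h)$. These are Jackson integrals in the variable $z$. Such a sum inverts $e^{t}-1$, where $t=\h\partial_{x}$, whereas an ordinary integral with an exponential weight inverts $t-v$. The residue theorem relates the two operations. For $R\in R_{0}+2\pi\N$, let $\varpi_{R}$ be the finite measure
$$\varpi_{R}:=\sum_{v\in2\pi i\Z,\ |v|<R}\d_{v}\;-\;\frac{1}{2\pi i}\,\frac{dv}{e^{v}-1}\bigg|_{|v|=R}.$$
Then
\begin{equation}\label{poisson}
\int\frac{e^{t}-1}{t-v}\,d\varpi_{R}(v)=1\qquad\hbox{for }|t|<R.
\end{equation}
In case $(\partial)$ we put $\varpi_{R}:=\d_{0}$.

A \emph{colour} is a pair $c=(j,v)$ with $1\leq j\leq r$. In case $(\Delta)$ we require $v\in2\pi i\Z$ or $|v|\geq R_{0}$, and in case $(\partial)$ we require $v=0$. Put
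$$o:=(1,0),\qquad\a_{c}:=p_{1}-p_{j}-v.$$
Thus $\a_{o}=0$, and $\a_{c}$ has no zero on $\overline{U}$ if $c\neq o$. For $c\neq o$ and small $\xi$, define $\Theta_{c}^{\xi}(x)$ near $x$ by $\int_{x}^{\Theta_{c}^{\xi}(x)}\a_{c}\,dx=\xi$.

A \emph{word} is a sequence $\w=(c_{0},\dots,c_{n})$ of colours $c_{k}=(j_{k},v_{k})$ with $c_{0}=o$. We write $\w'$ for the word without its last letter. We attach a variable $\xi_{k}$ to each letter $c_{k}\neq o$. Put $x_{0}^{*}:=x_{-}$. Put $x^{*}_{k+1}:=x^{*}_{k}$ if $c_{k}=o$, and $x^{*}_{k+1}:=\Theta_{c_{k}}^{\xi_{k}}(x_{k}^{*})$ otherwise. Starting from $g_{(o)}:=1$, define
\begin{equation}\label{defg}
g_{\w}(x):=\left\{\begin{array}{ll}
\displaystyle\int_{x_{n}^{*}}^{x}M_{j_{n}j_{n-1}}\,g_{\w'}\,dx&\hbox{if }c_{n}=o,\\[10pt]
\big(M_{j_{n}j_{n-1}}\,g_{\w'}/\a_{c_{n}}\big)\big(\Theta_{c_{n}}^{-\xi_{n}}(x)\big)&\hbox{if }c_{n}\neq o.
\end{array}\right.
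\end{equation}
This function is holomorphic in $x$, the $\xi_{k}$ and $\h$, near $U\times\{0\}\times\{0\}$. Let $I_{\w}(x,\h)$ be its formal Laplace transform, obtained from its Taylor series by replacing each $\xi_{k}^{l}$, $l\geq0$, with $l!\,\h^{l+1}$.

If $c_{n}\neq o$, then $(\partial_{x}+\a_{c_{n}}\partial_{\xi_{n}})g_{\w}=0$. So in both cases
\begin{equation}\label{rec}
(\h\partial_{x}+\a_{c_{n}})I_{\w}=\h M_{j_{n}j_{n-1}}I_{\w'}.
\end{equation}
Each letter different from $o$ contributes a factor $\h$ to $I_{\w}$, and so does each pair of consecutive letters $o$. Hence $I_{\w}$ has order at least $n/2$ in $\h$, and we may define
\begin{equation}\label{defphi}
\varphi:=\sum_{n\geq0}\ \sum_{j_{1},\dots,j_{n}}\ \int I_{\w}\,e_{j_{n}}\;d\varpi_{R}(v_{1})\cdots d\varpi_{R}(v_{n}).
\end{equation}

\begin{propo}\label{formal}
The series $\varphi=e_{1}+O(\h)$ solves (\ref{sys}). It depends neither on $R$ nor on $U$, and so it is defined on all of $\X$.
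\end{propo}

\begin{proof}
Let $\psi_{c}$ be the sum of the $I_{\w}$ over the words ending with $c$, integrated over the intermediate letters. Then $\varphi_{j}=\int\psi_{(j,v)}d\varpi_{R}(v)$, and (\ref{rec}) gives $(\D_{j}-v)\psi_{(j,v)}=\h(M\varphi)_{j}$. This settles case $(\partial)$. In case $(\Delta)$, the function $F_{v}(t)=(e^{t}-1)/(t-v)$ is holomorphic for $|t|<R$ whenever $v$ is in the support of $\varpi_{R}$. Therefore
$$(e^{\D_{j}}-1)\psi_{(j,v)}=F_{v}(\D_{j})\,\h(M\varphi)_{j}.$$
Integrating in $v$ and using (\ref{poisson}) gives (\ref{sys}).

The coefficients of $I_{\w}$ are holomorphic in each $v_{k}$ for $|v_{k}|\geq R_{0}$. By the residue theorem, $\varpi_{R'}-\varpi_{R}$ annihilates such functions. So $\varphi$ does not depend on $R$. The definition of $I_{\w}$ does not involve $U$.
\end{proof}

\subsection{The Borel transform of a word}
From now on we fix $x_{+}\in U$, whose projection differs from that of $x_{-}$. Let $x^{\flat}:[0,1]\to U$ be the segment from $x_{-}$ to $x_{+}$, parametrized affinely in $\zeta$.

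Let $\w$ be a word with $a\geq1$ letters different from $o$. On $\X^{n}$, with $x_{0}:=x_{-}$ and $x_{n+1}:=x_{+}$, define a function $\Phi_{\w}$ and forms $\omega_{\w,d}$ by
$$\Phi_{\w}:=\sum_{k=0}^{n}\int_{x_{k}}^{x_{k+1}}\a_{c_{k}}dx,\qquad
\sum_{d\geq0}\h^{d}\omega_{\w,d}:=\prod_{k=1}^{n}M_{j_{k}j_{k-1}}(x_{k},\h)\;dx_{1}\wedge\dots\wedge dx_{n}.$$
Write $g_{\w}=\sum_{d}\h^{d}g_{\w,d}$, and put
$$f_{\w,d}(\xi):=\xi^{a-1}\int g_{\w,d}(x_{+};\xi\tau)\,d\tau,$$
where $\tau$ runs over the standard simplex of dimension $a-1$. The Borel transform of $I_{\w}(x_{+},\h)$ is the formal sum $\sum_{d}\partial_{\xi}^{-d}f_{\w,d}$, where primitives vanish at $0$.

Consider the product of two simplices
$$Q_{\w}:=\Big\{\tau\in[0,1]^{n+1}\ \Big|\ \sum_{c_{k}=o}\tau_{k}=\sum_{c_{k}\neq o}\tau_{k}=1\Big\},$$
which has dimension $n-1$. A \emph{cycle} is a continuous map $G=(x_{1},\dots,x_{n})$ from $Q_{\w}\times(\R/2\pi\Z)$ to $\X^{n}$ such that $x_{k}=x_{k+1}$ wherever $\tau_{k}=0$, for $0\leq k\leq n$. If $\Phi_{\w}\circ G$ omits the value $\xi$, put
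$$J_{d}(G,\xi):=\frac{1}{2\pi i}\int_{G}\frac{\omega_{\w,d}}{\Phi_{\w}-\xi}.$$
The integrand is a holomorphic form of top degree. It is closed, and it restricts to zero on the hypersurfaces $x_{k}=x_{k+1}$. So $J_{d}$ is a pairing with a relative homology class. It is holomorphic in $\xi$, it is invariant under homotopies through cycles omitting $\xi$, and it is computed by pull-back when $G$ is Lipschitz.

We write $s_{k}$ for the sum of the $\tau_{l}$ with $l<k$ and $c_{l}=o$.

\begin{lem}\label{germ}
Let $G_{\e}$, for small $\e>0$, be cycles such that, uniformly in $(\tau,\theta)$,
\begin{equation}\label{std}
x_{k}=x^{\flat}(s_{k})+O(\e),\qquad x_{k+1}-x_{k}=\frac{\tau_{k}\,\e e^{i\theta}}{\a_{c_{k}}(x^{\flat}(s_{k}))}+O(\e^{2})\ \hbox{ if }c_{k}\neq o.
\end{equation}
Then, for a suitable orientation of $Q_{\w}$, we have $J_{d}(G_{\e},\xi)=f_{\w,d}(\xi)$ when $\e$ is small and $|\xi|<\e/2$.
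\end{lem}

\begin{proof}
We first treat a model cycle. Put $\eta=\e e^{i\theta}$ and $\xi_{k}=\tau_{k}\eta$. Define $x_{n},\dots,x_{1}$ downwards from $x_{n+1}=x_{+}$. If $c_{k}\neq o$, let $x_{k}=\Theta_{c_{k}}^{-\xi_{k}}(x_{k+1})$. If $c_{k}=o$, let
$$\zeta(x_{k})-\zeta(x_{k}^{*})=\frac{s_{k}}{s_{k+1}}\big(\zeta(x_{k+1})-\zeta(x_{k+1}^{*})\big).$$
By downward induction, $\zeta(x_{k})-\zeta(x_{k}^{*})$ is the product of $s_{k}$ and a smooth function. Hence we obtain a smooth cycle. It satisfies (\ref{std}), and $\Phi_{\w}=\eta$ on it.

If $c_{k}\neq o$, then $dx_{k}=-d\xi_{k}/\a_{c_{k}}(x_{k})$ modulo $dx_{k+1}$. If $c_{k}=o$, the point $x_{k}$ describes the segment from $x_{k}^{*}$ to $x_{k+1}$ as $s_{k}$ goes from $0$ to $s_{k+1}$. So integration over the simplex of the letters $o$ reproduces (\ref{defg}), and gives $\pm g_{\w,d}\bigwedge d\xi_{k}$. Integration over the other simplex gives $\pm f_{\w,d}(\eta)d\eta$. Cauchy's formula proves the lemma for the model.

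Now interpolate linearly, in the coordinate $\zeta$, between $G_{\e}$ and the model. All the intermediate maps are cycles satisfying (\ref{std}). On them $\Phi_{\w}=\e e^{i\theta}+O(\e^{2})$, so they omit $\xi$.
\end{proof}

\section{Deformation of coloured paths}\label{sec3}

\subsection{A compact space of colourings}
In case $(\Delta)$, we add the colours $(j,\infty)$. With the topology of the Riemann sphere on $v$, the set $\Co^{+}$ of all colours is then compact, and $o$ is an isolated point. Let $\Co\subset\Co^{+}$ be the compact subset where $v\in2\pi i\Z\cup\{\infty\}$. In case $(\partial)$, $\Co=\Co^{+}$ is the finite set of colours. If $c,c'\in\Co$ have finite $v$, then $\a_{c}-\a_{c'}$ is a gap, and it is non zero when $c\neq c'$. Put
$$w_{c}:=1\ \hbox{ if }v=0,\qquad w_{c}:=-1/v\ \hbox{ otherwise},\qquad\b_{c}:=w_{c}\a_{c}.$$
These extend continuously to $v=\infty$, where $w_{c}=0$ and $\b_{c}=1$.

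Let $\K^{+}$ be the set of positive measures $\mu$ on $[0,2]\times\Co^{+}$ which project to the Lebesgue measure on $[0,2]$ and give mass $1$ to $[0,2]\times\{o\}$. It is compact for the weak topology. We metrize this topology by $\sum_{k\geq1}2^{-k}|\int f_{k}\,d(\mu-\mu')|$, where $(f_{k})$ is dense in the unit ball of
$$\U:=C([0,2]\times\Co^{+},\C).$$
This distance is at most the total variation distance. Let $\K\subset\K^{+}$ be the set of measures carried by $[0,2]\times\Co$.

For $\mu\in\K^{+}$ and $u\in\U$, put
$$\hat u:=u+\Big(x_{+}-x_{-}-\int wu\,d\mu\Big)\mathbf{1}_{o},\qquad x(s):=x_{-}+\int_{[0,s]\times\Co^{+}}w\hat u\,d\mu .$$
This is a Lipschitz path in $\C$ from $x_{-}$ to $x_{+}$. It depends continuously on $(\mu,u)$ for the uniform norm. We call $(\mu,u)$ a \emph{state} if the path avoids $\Sigma$ and lifts to a path from $x_{-}$ to $x_{+}$ in $\X$. The states form an open set. The \emph{action} of a state is
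$$\Phi(\mu,u):=\int\b_{c}(x(s))\,\hat u(s,c)\,d\mu .$$
It is continuous, and holomorphic in $u$. For a variation $h$ of $u$, put $\hat h:=h-(\int wh\,d\mu)\mathbf{1}_{o}$. The corresponding derivatives are
$$\d x(s)=\int_{[0,s]\times\Co^{+}}w\hat h\,d\mu,\qquad\d\Phi=\int\big(\b_{c}(x)\hat h+\b_{c}'(x)\,\d x\,\hat u\big)d\mu .$$
These formulas also make sense for a bounded Borel function $h$.

Given a word $\w$ with $a\geq1$ and a point $\tau\in Q_{\w}$, put $t_{k}:=\tau_{0}+\dots+\tau_{k-1}$. Let $\mu_{\tau}\in\K^{+}$ be the measure that gives the colour $c_{k}$ to the interval $[t_{k},t_{k+1}]$. Let $u(\mu,\theta)$ be a continuous family such that the pairs $(\mu_\tau,u(\mu_\tau,\theta))$ are states. Then
\begin{equation}\label{cyc}
G(\tau,\theta):=\big(x(t_{1}),\dots,x(t_{n})\big)
\end{equation}
is a cycle, and $\Phi_{\w}\circ G=\Phi(\mu_{\tau},u(\mu_{\tau},\theta))$. In this way one family of states provides a cycle for every word.

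\begin{lem}\label{init}
There are $\e_{0}>0$ and a continuous family of states $(\mu,u^{0}(\mu,\eta))$, for $\mu\in\K^{+}$ and $|\eta|\leq\e_{0}$, whose action is $\eta$. For every word with $a\geq1$, the cycles attached to $u^{0}(\mu,\e e^{i\theta})$ satisfy (\ref{std}).
\end{lem}

\begin{proof}
Put $\bar s:=\mu([0,s]\times\{o\})$. For small $\eta'$, let
$$u(s,o):=(x^{\flat})'(\bar s),\qquad u(s,c):=\eta'/\b_{c}(x^{\flat}(\bar s))\quad\hbox{for }c\neq o.$$
Uniformly in $\mu$, we have $x(s)=x^{\flat}(\bar s)+O(\eta')$ and $\Phi=\eta'+O(\eta'^{2})$. Moreover $\Phi$ is holomorphic in $\eta'$. So we can solve $\Phi=\eta$ for $\eta'$, continuously in $(\mu,\eta)$. On an interval of colour $c_{k}\neq o$ we have $\bar s=s_{k}$, which gives (\ref{std}).
\end{proof}

\subsection{Moving the action}
\begin{center}\textbf{In the rest of this section, we only consider states with $\mu\in\K$.}\end{center}

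Let $\sigma:=|w\hat u|\mu$. We control a state by two kinds of quantities. The first is its \emph{length}
$$\ell:=\int m(x(s))\,d\sigma.$$
By Lemma~\ref{gap}(1), $\log m$ has local Lipschitz constant at most $C_{1}/\rho$. So the upper derivative of $\ell$ in the direction $h$ is at most
$$\|h\|_{\ell}:=\int m(x)\Big(|w\hat h|+C_{1}\frac{|\d x|}{\rho(x)}|w\hat u|\Big)d\mu .$$

The second kind will control the integers $v/2\pi i$. A \emph{test function} is a smooth real function $f$ on $\C$ such that $df$ has compact support in $X$. Put
$$N_{f}:=\int\a_{c}(x)\,df_{x}(w\hat u)\,d\mu=\int\b_{c}(x)\big(\partial f(x)\,\hat u\pm\bar\partial f(x)\,\overline{\hat u}\big)d\mu,$$
where the sign is $+$ if $v=0$ and $-$ otherwise. The second expression gives the meaning of the first at $v=\infty$. Let $\|h\|_{f}$ be the maximum modulus of the derivative of $N_{f}$ in the directions $e^{i\theta}h$. The quantities $\ell$ and $N_f$ are continuous functions of the state, and so are the seminorms $\|h\|_{\ell}$ and $\|h\|_{f}$ for fixed $h\in\U$.

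We now measure how far a state is from being locally of one colour. Fix a small $\kappa>0$, with $\kappa\leq|x_{+}-x_{-}|/2$. The measure $\sigma/\rho(x)$ has mass at least $2\kappa$. Cut $[0,2]$ into intervals $W_{1},\dots,W_{K}$, with $K\geq2$, to which it gives the same mass, lying in $[\kappa/2,\kappa]$. We identify an interval $W$ with $W\times\Co$. For $k<K$, put $V_{k}:=W_{k}\cup W_{k+1}$. Let $z_{k}$ be the point of the path at the left end of $W_{k}$. By Lemma~\ref{gap}(1),
\begin{equation}\label{slow}
\hbox{along }V_{k}\hbox{, the functions }\rho,\ m\hbox{ and all gaps equal their value at }z_{k}\hbox{ times }1+O(\kappa).
\end{equation}
In particular, $\sigma(W_{k})$ and $\sigma(V_{k})$ are comparable to $\kappa\rho(z_{k})$. Note that $\sigma$ gives no mass to $v=\infty$. Put
$$D_{k}:=\frac{1}{\sigma(V_{k})}\iint_{V_{k}\times V_{k}}|\a_{c}-\a_{c'}|(z_{k})\,d\sigma\,d\sigma',\qquad D_{\infty}:=\int_{v=\infty}|\hat u|\,d\mu,$$
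and $D:=D_{\infty}+\sum_{k}D_{k}$. By averaging, there are colours $c^{k}\in\Co$, with finite $v$, such that
\begin{equation}\label{major}
\int_{V_{k}}|\a_{c}-\a_{c^{k}}|(z_{k})\,d\sigma\leq D_{k}.
\end{equation}

The first of the next two lemmas says that the action can be moved at speed $D$, at a cost proportional to $D$. The second says that $D$ is small only near finitely many periods.

\begin{lem}\label{move}
If $\kappa$ is small enough, every state admits a bounded Borel variation $h$ with
$$|\d\Phi|\geq D/4,\qquad|h|\leq2|\hat u|,\qquad|\d x|\leq\rho(x),\qquad\|h\|_{\ell}\leq C_{2}D,\qquad\|h\|_{f}\leq C_{f}D$$
for all test functions $f$. The constants $C_{2}$ and $C_{f}$ do not depend on the state.
\end{lem}

\begin{proof}
Fix $k$, and write $V=V_{k}$ and $\bar\a=\a_{c^{k}}$. Define
$$e(c):=\frac{1}{\sigma(V)}\int_{V}\mathrm{sgn}\,\overline{(\a_{c}-\a_{c'})(z_{k})}\;d\sigma',$$
where $\mathrm{sgn}\,t=t/|t|$ and $\mathrm{sgn}\,0=0$. Then $|e|\leq1$. Antisymmetry and the definition of $m$ give
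\begin{equation}\label{three}
\int_{V}e\,d\sigma=0,\qquad\int_{V}\a_{c}(z_{k})\,e\,d\sigma=\frac{D_{k}}{2},\qquad m(z_{k})\int_{V}|e|\,d\sigma\leq D_{k}.
\end{equation}
Let $h_{k}:=e\,|w\hat u|/w$ on the part of $V$ where $v$ is finite, and $h_{k}:=0$ elsewhere. Then $wh_{k}\mu=e\sigma$ on $V$, and $\hat h_{k}=h_{k}$. The variation $\d x$ vanishes outside the interior of $V$, and
\begin{equation}\label{dx}
|\d x|\leq\min\big(\sigma(V),\,D_{k}/m(z_{k})\big).
\end{equation}

The variation of $\int_{V}\bar\a\,dx$ is zero, because the ends of $V$ do not move. Therefore
$$\d\Phi=\int_{V}(\a_{c}-\bar\a)(x)\,e\,d\sigma+\int_{V}(\a_{c}-\bar\a)'(x)\,\d x\,w\hat u\,d\mu .$$
By (\ref{slow}), (\ref{major}) and (\ref{three}), the first term is $D_{k}/2+O(\kappa)D_{k}$. By Lemma~\ref{gap}(1), (\ref{major}) and $|\d x|=O(\kappa)\rho$, the second term is $O(\kappa)D_{k}$. So $\mathrm{Re}\,\d\Phi\geq D_{k}/4$ for small $\kappa$. The bound $\|h_{k}\|_{\ell}\leq CD_{k}$ follows from (\ref{slow}), (\ref{three}) and (\ref{dx}).

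For $N_{f}$, write $\a_{c}=(\a_{c}-\bar\a)+\bar\a$. The variation of the first part is at most $C_{f}\int_{V}|\a_{c}-\bar\a|\,d\sigma$, which is $O(D_{k})$. After an integration by parts, the variation of the second part is
$$\int_{V}\bar\a'(x)\big(\d x\;df(dx)-df(\d x)\,dx\big).$$
On the support of $df$, the function $\bar\a'$ is bounded independently of the colour, and $m$ is bounded below. So (\ref{dx}) bounds this term by a constant times $D_{k}$. The same estimates hold for $e^{i\theta}h_{k}$.

Finally, let $h_{\infty}:=|\hat u|\mathbf{1}_{v=\infty}$. For this variation, $\d x=0$, $\d\Phi=D_{\infty}$, $\|h_{\infty}\|_{\ell}=0$ and $\|h_{\infty}\|_{f}=O(D_{\infty})$. Almost every $s$ lies in at most two intervals $V_{k}$, so $h:=h_{\infty}+\sum h_{k}$ has the required properties.
\end{proof}

\begin{lem}\label{crit}
For every $L_{1}$ there is a finite family of test functions $f_{b}$ with the following property. For every $L_{2}$, there are a finite set $\Omega\subset\Pi(x_{-},x_{+})$ and constants $C,D_{0}>0$ such that
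$$\ell\leq L_{1},\quad\max_{b}|N_{f_{b}}|\leq L_{2},\quad D\leq D_{0}\qquad\Longrightarrow\qquad\mathrm{dist}(\Phi,\Omega)\leq CD.$$
\end{lem}

\begin{proof}
By Lemma~\ref{gap}(3), the path stays in a compact set $\Lambda\subset\C\setminus E$ that depends only on $L_{1}$. Let $P:=(B\cap\Lambda)\cup\{x_{-},x_{+}\}$. Around each $b\in P$, draw an open \emph{inner disc} of radius $r_{0}$ and an open \emph{outer disc} of radius $2r_{0}$. We take $r_{0}$ so small that the closed outer discs are disjoint, contain no point of $\Sigma$ other than their centres, and lie in the neighbourhoods of Lemma~\ref{gap}(2) when $b\in B$. Let $f_{b}$ be a test function equal to $1$ on the outer disc of $b$ and to $0$ on the other outer discs.

\emph{Reduction to one colour at a time.} Let $c(s):=c^{k}$ on $W_{k}$ for $k<K$, and $c(s):=c^{K-1}$ on $W_{K}$. By (\ref{slow}) and (\ref{major}),
\begin{equation}\label{mono}
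\Phi=\int\a_{c(s)}\,dx+O(D),\qquad N_{f_{b}}=\int\a_{c(s)}\,df_{b}+O(D).
\end{equation}
Since $W_{k+1}$ lies in both $V_{k}$ and $V_{k+1}$, the same estimates give
\begin{equation}\label{jumps}
\sum_{k}\rho(z_{k+1})\,|\a_{c^{k}}-\a_{c^{k+1}}|(z_{k+1})=O(D).
\end{equation}
The function $\rho m$ is bounded below on $\Lambda$ outside the inner discs centred on $B$. So, if $D_{0}$ is small, $c(s)$ changes only inside these discs.

\emph{Reduction to a period.} Consider the maximal arcs of the path whose interior avoids the closed inner discs and which are not contained in an outer disc. Each of them has a single colour and Euclidean length at least $r_{0}$. Their total Euclidean length is $O(L_{1})$, so their number is bounded. Extend each arc radially, at both ends, to the centres of the discs. Call the resulting paths $\gamma_{e}$, and let $\a_{e}$ be the gap carried by $\gamma_{e}$.

Between two consecutive arcs, the path stays in one outer disc. There we integrate $\a_{c(s)}$ by means of the radial primitives. By Lemma~\ref{gap}(2), each change of colour produces an error bounded by a constant times the corresponding term of (\ref{jumps}). Hence
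$$\Phi=\omega+O(D),\qquad\omega:=\sum_{e}\int_{\gamma_{e}}\a_{e}\,dx.$$
No change of colour occurs in the discs of $x_{\pm}$, so $\omega\in\Pi(x_{-},x_{+})$.

\emph{Finiteness.} In case $(\Delta)$, write $\a_{e}=\a_{e}^{0}+2\pi in_{e}$, with $n_e\in\Z$ and $|\mathrm{Im}\,\a_{e}^{0}|\leq\pi$ at the origin of the arc. In case $(\partial)$, put $n_{e}=0$ and $\a_e^0=\a_e$. The arcs have bounded length, lie in a fixed compact subset of $X$, and end on the inner circles. By Ascoli's theorem, the pairs formed by an arc and its gap $\a_{e}^{0}$ range over a compact set. On this set, $\int_{\gamma_{e}}\a_{e}^{0}\,dx$ is locally constant by Cauchy's theorem, so it takes finitely many values. The integrals $\int_{\gamma_{e}}\a_{e}^{0}\,df_{b}$ are bounded.

Let $k_{b}$ be the sum of the $n_{e}$ over the paths ending at $b$, minus the sum over the paths starting at $b$. Then
$$\omega=\sum_{e}\int_{\gamma_{e}}\a_{e}^{0}\,dx+2\pi i\sum_{b\in P}k_{b}\,b,\qquad
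N_{f_{b}}=\sum_{e}\int_{\gamma_{e}}\a_{e}^{0}\,df_{b}+2\pi ik_{b}+O(D).$$
The second equality bounds the integers $k_{b}$ in terms of $L_{1}$ and $L_{2}$. The first then shows that $\omega$ takes only finitely many values. We take for $\Omega$ the set of these values.
\end{proof}

\section{Analytic continuation of the Borel transform}\label{sec4}

\subsection{Resurgence of the WKB solutions}
Fix $L>0$. We choose the constants in the following order, taking maxima over the states $(\mu,u^{0}(\mu,\eta))$ of Lemma~\ref{init} with $\mu\in\K$. First put
$$L_{1}:=\max\ell+10\,C_{2}L+1.$$
Let the $f_{b}$ be given by Lemma~\ref{crit}, and put
$$C_{3}:=\max_{b}C_{f_{b}},\qquad L_{2}:=\max_{b}\max|N_{f_{b}}|+10\,C_{3}L+1.$$
Let $\Omega_{L}$ be the resulting set $\Omega$, together with the period $0$. It is essential that $\Omega_{L}$ is chosen before the path of continuation.

Now let $\gamma$ be a path as in Definition~\ref{defres}. Choose $t_{*}>0$ such that $|\gamma|\leq\e_{0}/2$ on $[0,t_{*}]$. Then choose $0<\e<\min(1,\e_{0}/2)$ such that $\gamma([t_{*},1])$ is at distance more than $2\e$ from $\Omega_{L}$.

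\step{Step 1: Lifting the path.}

\begin{lem}\label{lift}
There is a continuous family of states $(\mu,u_{t}(\mu,\theta))$, for $\mu\in\K$, $\theta\in\R/2\pi\Z$ and $t\in[0,1]$, with action $\gamma(t)+\e e^{i\theta}$ and with $u_{0}(\mu,\theta)=u^{0}(\mu,\e e^{i\theta})$.
\end{lem}

\begin{proof}
For $t\leq t_{*}$, take $u_{t}:=u^{0}(\mu,\gamma(t)+\e e^{i\theta})$. Let $\mathcal{O}\subset\K\times\U$ be the open set of states with
$$\ell<L_{1},\qquad\max_{b}|N_{f_{b}}|<L_{2},\qquad\mathrm{dist}(\Phi,\Omega_{L})>\e.$$
By Lemma~\ref{crit}, $D$ is bounded below on $\mathcal{O}$ by a positive constant. At a point of $\mathcal{O}$, take the variation of Lemma~\ref{move} and divide it by $\d\Phi$. Then approximate it in $L^{1}(\mu)$ by a continuous function with the same uniform bound. We obtain $h\in\U$ such that
\begin{equation}\label{pseudo}
\begin{gathered}
|\d\Phi-1|<\tfrac12,\qquad\|h\|_{\ell}<5C_{2},\qquad\|h\|_{f_{b}}<5C_{3},\\
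|\d x|<C_{4}\,\rho(x),\qquad\|h\|_{\infty}<C_{4}(1+\|u\|_{\infty}),
\end{gathered}
\end{equation}
where $C_{4}$ depends on $\e$ but not on the point of $\mathcal{O}$.

These conditions are convex in $h$, and open in $(\mu,u)$ for fixed $h$. As in the construction of pseudo-gradients by Palais \cite{Pa}, a locally finite and locally Lipschitz partition of unity on the metric space $\mathcal{O}$ gives a field $h(\mu,u)$ satisfying (\ref{pseudo}) everywhere. Put $H:=h/\d\Phi$. This field is continuous. It is locally Lipschitz in $u$, locally uniformly in $\mu$. For $t\geq t_{*}$, solve
$$\frac{du_{t}}{dt}=\gamma'(t)\,H(\mu,u_{t}).$$

As long as the solution exists, its action is $\gamma(t)+\e e^{i\theta}$. Moreover (\ref{pseudo}) gives $\ell\leq L_{1}-1$ and $|N_{f_{b}}|\leq L_{2}-1$. By Gronwall's lemma, $\|u_{t}\|_{\infty}$ stays bounded and $\min_{s}\rho(x(s))$ stays bounded below. So, at the end of its interval of existence, the solution has a limit which lies in $\mathcal{O}$. Hence it exists up to $t=1$. It depends continuously on $(\mu,\theta)$.
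\end{proof}

\step{Step 2: Making the family Lipschitz.}

Let $\K_{R}\subset\K^{+}$ be the set of measures carried by the colours with $v\in2\pi i\Z$ or $R\leq|v|\leq\infty$. It contains $\mu_{\tau}$ for all the words with $a\geq1$ that occur in (\ref{defphi}). The compact sets $\K_{R}$ decrease to $\K$. In case $(\partial)$ they are all equal to $\K$.

\begin{lem}\label{lip}
There are $R$ and a continuous family of states $(\mu,\tilde u_{t}(\mu,\theta))$, for $\mu\in\K_{R}$, such that:
\begin{enumerate}
\item $|\Phi-\gamma(t)-\e e^{i\theta}|<\e/4$, and the paths stay in a fixed compact subset of $\X$;
\item $\tilde u_{t}$ is bounded and Lipschitz in $(\mu,\theta)$, uniformly in $t$, for the total variation distance on $\mu$;
\item the segment from $\tilde u_{0}(\mu,\theta)$ to $u^{0}(\mu,\e e^{i\theta})$ in $\U$ consists of states with $|\Phi-\e e^{i\theta}|<\e/4$.
\end{enumerate}
\end{lem}

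\begin{proof}
The states of Lemma~\ref{lift} form a compact set. So there is $\d>0$ such that every pair in $\K^{+}\times\U$ within distance $\d$ of $(\mu,u_{t}(\mu,\theta))$ is a state satisfying (1).

Cover $\K$ by finitely many small balls of $\K^{+}$ with centres $\mu_{l}\in\K$. Choose Lipschitz functions $\chi_{l}\geq0$, supported in these balls, whose sum is $1$ on a neighbourhood of $\K$. This neighbourhood contains $\K_{R}$ for large $R$. Put
$$\tilde u_{t}(\mu,\theta):=\sum_{l}\chi_{l}(\mu)\,u_{t}^{\sharp}(\mu_{l},\theta),$$
where $\sharp$ denotes convolution in $\theta$ with a smooth approximation of the identity. Then (2) holds. If the balls are small enough and the approximation is close enough, (1) and (3) follow from the uniform continuity of $u_{t}$ and of $u^{0}$.
\end{proof}

\step{Step 3: Estimate for one word.}

We fix this value of $R$. By Proposition~\ref{formal}, we may use it in (\ref{defphi}).

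\begin{lem}\label{word}
Let $\w$ be a word occurring in (\ref{defphi}), with $a\geq1$. Each germ $f_{\w,d}$ continues analytically along $\gamma$. Its continuation at time $t$ is holomorphic on the disc $|\xi-\gamma(t)|<\e/2$, where it satisfies
$$|f_{\w,d}(\xi)|\leq C^{n+d}\,\frac{n^{n/2}}{(n-1)!}.$$
The constant $C$ does not depend on $\w$, $d$ or $t$.
\end{lem}

\begin{proof}
Let $G_{t}$ be the cycle attached to $\tilde u_{t}$ by (\ref{cyc}). On this cycle, $|\Phi_{\w}-\xi|>\e/4$ for every $\xi$ in the disc. So $J_{d}(G_{t},\cdot)$ is holomorphic on the disc. By homotopy invariance, these functions continue one another as $t$ varies.

By Lemma~\ref{lip}(3), we may replace $G_{0}$ with the cycle attached to $u^{0}(\mu,\e e^{i\theta})$. For $\xi$ close to $0$, we may then shrink the radius $\e$ as much as we like. Lemmas~\ref{init} and~\ref{germ} show that $J_{d}(G_{0},\cdot)=f_{\w,d}$ near $0$.

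It remains to prove the bound. On each of the two simplices of $Q_{\w}$, take the partial sums of the $\tau_{k}$ as coordinates. Increasing one coordinate by $\d$ increases some $\tau_{k}$ by $\d$. It also decreases $\tau_{l}$ by $\d$, where $l>k$ is the next index belonging to the same simplex. Only $t_{k+1},\dots,t_{l}$ move, so $\mu_{\tau}$ changes by at most $2(l-k)\d$ in total variation. By Lemma~\ref{lip}(2), every vertex of $G_{t}$ moves by at most $C(l-k)\d$. The derivatives of the vertices in $\theta$ are bounded by $C$.

The integers $l-k$ have sum at most $2n$, so their product is at most $4^{n}$. By Hadamard's inequality, the Jacobian determinant of $G_{t}$ has modulus at most $(4C)^{n}n^{n/2}$. The volume of $Q_{\w}$ is
$$\frac{1}{(a-1)!\,(n-a)!}\leq\frac{2^{n-1}}{(n-1)!}.$$
Finally, the vertices stay in a fixed compact subset of $\X$. There, Cauchy's estimate in $\h$ bounds the coefficient of $\omega_{\w,d}$ by $C^{n+d}$. The lemma follows after enlarging $C$.
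\end{proof}

\step{Step 4: The main result.}

\begin{theo}\label{main}
Assume \textbf{(H1)} and \textbf{(H2)}. Let $x_{-}\in\X$, and let $y=T\varphi$ be the WKB amplitude of Proposition~\ref{formal}. For every $x_{+}\in\X$ whose projection differs from that of $x_{-}$, the entries of $y(x_{+},\h)$ are resurgent. The finite sets $\Omega_{L}$ may be taken in $\Pi(x_{-},x_{+})$.
\end{theo}

\begin{proof}
The words containing only the letter $o$ contribute $\exp\big(\int_{x_{-}}^{x_{+}}M_{11}(x,\h)dx\big)e_{1}$ to $\varphi$. This series converges, so its Borel transform is entire. The other words contribute
\begin{equation}\label{sum}
\sum_{n\geq1}\ \sum_{d\geq0}\ \sum_{j_{1},\dots,j_{n}}\ \int\partial_{\xi}^{-d}f_{\w,d}\;e_{j_{n}}\;d\varpi_{R}(v_{1})\cdots d\varpi_{R}(v_{n})
\end{equation}
to the Borel transform, and each Taylor coefficient at $0$ involves finitely many pairs $(n,d)$.

The continuations in Lemma~\ref{word} depend continuously on the $v_{k}$. Taking a $d$-fold primitive along $\gamma$ multiplies their bound by at most $(L+1)^{d}/d!$. Let $\|\varpi_{R}\|$ be the total variation of $\varpi_{R}$. On all the discs $|\xi-\gamma(t)|<\e/2$, the series (\ref{sum}) is dominated by
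$$\sum_{n\geq1}\sum_{d\geq0}\big(r\|\varpi_{R}\|\big)^{n}\,C^{n+d}\,\frac{n^{n/2}}{(n-1)!}\,\frac{(L+1)^{d}}{d!}<\infty .$$
For $t=0$, this shows that the Borel transform converges. For the other values of $t$, it gives the continuation along $\gamma$.
\end{proof}

Let $\Gamma$ be a loop in $X$, or in $X/2\pi i\Z$ if $A$ and $\Sigma$ are $2\pi i$-periodic, along which $\l_{1}$ returns to itself. The continuation of $y$ along $\Gamma$ is again a WKB amplitude for $\l_{1}$. So it equals $V_{\Gamma}(\h)\,y$ for an invertible series $V_{\Gamma}$, the \emph{Voros symbol} of $\Gamma$. The series $\log V_{\Gamma}$ is the \emph{quantum period}, with its classical term removed.

\begin{coro}\label{cor}
Let $y$ be a WKB amplitude normalized by $\Lambda(y(x_{1},\h))=1$, where $x_{1}\in\X$ and $\Lambda$ is a linear form on $\C^{r}$. Then the entries of $y(x,\h)$ are resurgent for every $x\in\X$. All the series $V_{\Gamma}$ and $\log V_{\Gamma}$ are resurgent.
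\end{coro}

\begin{proof}
Choose $x_{-}$ with a projection different from those of $x$ and $x_{1}$, and let $\tilde y$ be the amplitude of Theorem~\ref{main}. Then $y(x)=\tilde y(x)/\Lambda(\tilde y(x_{1}))$, and the denominator has a non zero constant term. So Theorem~\ref{ks} applies. Next, $V_{\Gamma}$ is the value of $\Lambda(y)$ at the endpoint of the lift of $\Gamma$ starting at $x_{1}$. Theorem~\ref{ks} applies again to its logarithm.
\end{proof}

\subsection{Examples}
Consider a scalar $q$-difference operator whose coefficients are Laurent polynomials in $z$ and $q^{1/2}$, and whose extreme coefficients do not vanish identically at $q=1$. Its classical limit is a curve $F(z,\l)=0$. Suppose that the edge polynomials of the Newton polygon of $F$ have no multiple non zero root. Then distinct branches $\l_{j}$ have distinct leading terms at $z=0$ and at $z=\infty$, so the companion system satisfies \textbf{(H1)} and \textbf{(H2)}. This holds for generic coefficients. Hence our results apply to the quantum mirror curves of toric Calabi--Yau threefolds, of any genus, at generic moduli. For instance, they apply to
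$$\psi(x+\h)+\psi(x-\h)=\big(a_{0}+a_{1}e^{x}+a_{2}e^{-x}\big)\psi(x),\qquad a_{1}a_{2}\neq0,$$
which is the curve of local $\mathbb{P}^{1}\times\mathbb{P}^{1}$. They also apply to the quantization of the curve $z+\l+z^{-1}\l^{-1}=a_{0}$ of local $\mathbb{P}^{2}$, where the quotient of the two eigenvalues tends to $-1$ at $z=0$.

In case $(\partial)$, the results apply to every polynomial matrix $A$ such that the leading coefficient of $A_{0}$ has distinct eigenvalues. They also apply to the equation $\h^{3}\psi'''+3\h\psi'+x\psi=0$, which is a form of the example of \cite{BNR}.

\begin{rem}\label{limits}
We compare Theorem~\ref{main} with the two closest works. The picture proposed in \cite{GHN} has two parts. First, the Borel singularities lie at central charges. Second, the local solutions obtained by summation jump on the walls of an exponential network. Theorem~\ref{main} proves the endless continuation that this picture presupposes, and confines the singularities to periods. The set $\Pi(x_{-},x_{+})$ is larger than the set of BPS central charges, since it allows any change of sheet at a point of $B$. We do not treat the second part.

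For Schr\"odinger equations, \cite{Ni} gives more than we do, namely a description of the Borel surface and Borel summability. Our constants come from compactness and give no control as $L\to\infty$. In exchange, the argument does not depend on the rank, on the type of the turning points, or on the geometry of the Stokes lines.
\end{rem}

\begin{thebibliography}{GHN}
\bibitem[AHT]{AHT} M. Alim, L. Hollands and I. Tulli, \emph{Quantum curves, resurgence and exact WKB}, SIGMA 19 (2023), 009.
\bibitem[BNR]{BNR} H. L. Berk, W. M. Nevins and K. V. Roberts, \emph{New Stokes' line in WKB theory}, J. Math. Phys. 23 (1982), 988--1002.
\bibitem[CNP]{CNP} B. Candelpergher, J.-C. Nosmas and F. Pham, \emph{Approche de la r\'esurgence}, Hermann, 1993.
\bibitem[CG]{CG} O. Costin and S. Garoufalidis, \emph{Resurgence of the Euler--MacLaurin summation formula}, Ann. Inst. Fourier 58 (2008), 893--914.
\bibitem[DDP]{DDP} E. Delabaere, H. Dillinger and F. Pham, \emph{R\'esurgence de Voros et p\'eriodes des courbes hyperelliptiques}, Ann. Inst. Fourier 43 (1993), 163--199.
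\bibitem[DL]{DL} F. Del Monte and P. Longhi, \emph{Monodromies of second order $q$-difference equations from the WKB approximation}, arXiv:2406.00175.
\bibitem[Dr]{Dr} T. Dreyfus, \emph{$q$-deformation of meromorphic solutions of linear differential equations}, arXiv:1501.02992.
\bibitem[Ec]{Ec} J. \'Ecalle, \emph{Cinq applications des fonctions r\'esurgentes}, Pr\'epublications d'Orsay, 1984.
\bibitem[FK]{FK} A. Fedotov and F. Klopp, \emph{The complex WKB method for difference equations and Airy functions}, SIAM J. Math. Anal. 51 (2019).
\bibitem[GK]{GK} S. Garoufalidis and R. Kashaev, \emph{Resurgence of Faddeev's quantum dilogarithm}, arXiv:2008.12465.
\bibitem[GT]{GT} A. Getmanenko and D. Tamarkin, \emph{Microlocal properties of sheaves and complex WKB}, Ast\'erisque 356 (2013).
\bibitem[GHN]{GHN} A. Grassi, Q. Hao and A. Neitzke, \emph{Exponential networks, WKB and topological string}, SIGMA 19 (2023), 064.
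\bibitem[HKT]{HKT} N. Honda, T. Kawai and Y. Takei, \emph{Virtual turning points}, Springer, 2015.
\bibitem[KS]{KS} S. Kamimoto and D. Sauzin, \emph{Iterated convolutions and endless Riemann surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 20 (2020), 177--215.
\bibitem[KoS]{KoS} M. Kontsevich and Y. Soibelman, \emph{Holomorphic Floer theory I: exponential integrals in finite and infinite dimensions}, arXiv:2402.07343.
\bibitem[Ne]{Ne} G. Nemes, \emph{On the Borel summability of formal solutions of certain higher-order linear ordinary differential equations}, J. Differential Equations (2025).
\bibitem[Ni]{Ni} N. Nikolaev, \emph{Geometry and resurgence of WKB solutions of Schr\"odinger equations}, arXiv:2410.17224.
\bibitem[Pa]{Pa} R. S. Palais, \emph{Lusternik--Schnirelman theory on Banach manifolds}, Topology 5 (1966), 115--132.
\bibitem[Sa]{Sa} D. Sauzin, \emph{Nonlinear analysis with resurgent functions}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015), 667--702.
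\bibitem[Vo]{Vo} A. Voros, \emph{The return of the quartic oscillator. The complex WKB method}, Ann. Inst. H. Poincar\'e Sect. A 39 (1983), 211--338.
\end{thebibliography}

\end{document}
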